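\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Euclidean nets and asymptotically normed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Net, Isometric embedding, Conjugate points, Volume growth, Gap theorem}
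\subjclass[2020]{Primary 53C24; Secondary 53C20, 53C22, 53C23}

\begin{abstract}
Suppose that a net of $\R^n$, for instance $\Z^n$, embeds isometrically in a complete connected Riemannian $n$-manifold $M$. Eilat and Klartag proved that $M$ is flat when $n=2$, and left the higher dimensions open. We prove, in every dimension, that $M$ has no conjugate points and stays at bounded distance from the net, and that $M$ is isometric to $\R^n$ if its Ricci curvature is bounded from below. The last assertion comes from a gap theorem which removes the periodicity from the Burago--Ivanov theorem on tori without conjugate points.
\end{abstract}

\maketitle

\section{Introduction}

A gap theorem asserts that a manifold which satisfies a one-sided condition everywhere, and resembles $\R^n$ closely enough at large distances, is $\R^n$. In the theorems of Greene and Wu \cite{GW} the resemblance is measured by the decay of the curvature. In those of Kasue and Sugahara \cite{KS} and of Bessa, Gimeno and Palmer \cite{BGP} it is measured by the decay of the second fundamental form. In this paper the information is purely metric, and no curvature is assumed to decay.

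A subset $X$ of a metric space is a \emph{$\delta$-net} if every point lies within distance $\delta$ of a point of $X$, and a \emph{net} if this holds for some $\delta>0$. A map $\varphi\colon X\to M$ is an \emph{isometric embedding} if it preserves the distance between any two points. Throughout, manifolds are smooth, connected, without boundary and of dimension $n\geq 2$.

\begin{theoremA}[Eilat--Klartag \cite{EK}]\label{thmEK}
Let $M$ be a complete Riemannian $n$-manifold in which a net of $\R^n$ embeds isometrically. Then $M$ is diffeomorphic to $\R^n$. If $n=2$, then $M$ is isometric to $\R^2$.
\end{theoremA}

This leaves open whether $M$ must be isometric to $\R^n$ when $n\geq3$. To our knowledge, the answer was known only when the curvature of $M$ has compact support, a case that reduces to boundary rigidity (see \cite{EK}). Our first result determines the global behavior of the geodesics of $M$, with no hypothesis on the curvature.

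\begin{theorem}\label{structure}
Let $X\subset\R^n$ be a $\delta$-net and let $\varphi\colon X\to M$ be an isometric embedding into a complete Riemannian $n$-manifold. Then
\begin{enumerate}
\item $\varphi(X)$ is a $3n\delta$-net of $M$.
\item Every geodesic of $M$ is minimizing. That is, $M$ is simply connected and has no conjugate points.
\end{enumerate}
\end{theorem}

The problem is thus reduced to one of Hopf type, whose model is the following.

\begin{theoremA}[Hopf \cite{Hopf} for $n=2$, Burago--Ivanov \cite{BI}]\label{thmBI}
A $\Z^n$-periodic Riemannian metric on $\R^n$ without conjugate points is flat.
\end{theoremA}

Without periodicity, flatness was proved for compactly supported perturbations of the Euclidean metric by Green and Gulliver \cite{GG} and Croke \cite{Cr1}. Guillarmou, Mazzucchelli and Tzou \cite{GMT} proved it for metrics that are asymptotically Euclidean to order greater than two. Bangert and Emmerich \cite{BE} proved that a complete plane without conjugate points is flat if its discs have area asymptotic to $\pi R^2$, and this is the last step in the proof of Theorem \ref{thmEK}. The analogous statement for universal covers of closed $n$-manifolds is due to Croke \cite{Cr2}.

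None of these results applies to the manifold of Theorem \ref{structure} when $n\ge 3$, since it comes with neither symmetries nor decay. We call an $n$-manifold \emph{asymptotically normed} if its distances agree with those of an $n$-dimensional normed space up to an error that is uniformly sublinear (Definition \ref{normed}). Periodic metrics have this property, and so does the manifold of Theorem \ref{structure}. We prove the following gap theorem.

\begin{theorem}\label{gap}
Let $M$ be a complete, simply connected Riemannian $n$-manifold without conjugate points and with Ricci curvature bounded from below. If $M$ is asymptotically normed, then $M$ is isometric to $\R^n$.
\end{theorem}

Together, the two theorems answer the question left by Theorem \ref{thmEK} for all manifolds with a lower Ricci bound.

\begin{theorem}\label{main}
Let $M$ be a complete Riemannian $n$-manifold with Ricci curvature bounded from below, and let $\varphi\colon X\to M$ be an isometric embedding of a net $X\subset\R^n$. Then $\varphi$ extends to an isometry of $\R^n$ onto $M$.
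\end{theorem}

The lower bound may be any negative constant. It is, however, a real restriction on our answer: for $n\geq 3$ we do not know whether it can be removed, so the problem in complete generality remains open.

Theorem \ref{gap} also contains Theorem \ref{thmBI}, which is the case $g=g_0$ of the next statement. No rate of convergence is required in it.

\begin{corollary}\label{periodic}
Let $g_0$ be a $\Z^n$-periodic Riemannian metric on $\R^n$, and let $g$ be a Riemannian metric with Ricci curvature bounded from below such that $|g-g_0|\to0$ at infinity. If $g$ has no conjugate points, then $g$ is flat.
\end{corollary}

The proof of Theorem \ref{gap} resembles in outline that of the gap theorem in \cite[\S5]{BGP}. There, the quotient $\vol(B_R)/\omega_nR^n$ is trapped: it starts at $1$ and increases, by the Bishop--G\"unther theorem, while the structure at infinity bounds its limit by $1$. We need a substitute for each of these two inequalities. For the first, we regard the geodesics as submanifolds of $M$ and study their extrinsic distance $r$ through the quantity $r|\nabla^\perp r|$, which is also estimated in \cite{KS,BGP}. This shows that a suitable mean of the quotient increases. For the second, we combine the John ellipsoid argument of Burago and Ivanov \cite{BI} with the volume convergence theorem of Colding and Cheeger--Colding \cite{Co,CC}. The general plan for Theorem \ref{main}, which is to exclude conjugate points and then compute the volume growth, is the one that Eilat and Klartag carried out for surfaces.

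\subsection{Outline of the paper}
Section \ref{prelim} contains the preliminaries: distance functions from poles in \S\ref{poles}, asymptotically normed manifolds in \S\ref{normedsec}, and the monotone mean in \S\ref{monosec}. Theorem \ref{structure} is proved in Section \ref{sec3} and Theorem \ref{gap} in Section \ref{sec4}. Theorem \ref{main} and Corollary \ref{periodic} are deduced in Section \ref{sec5}.

\section{Preliminaries}\label{prelim}

Geodesics have unit speed. We write $d_p=d(p,\cdot)$, $B_t(p)$ for the open ball, and $\omega_n$ for the volume of the unit ball of $\R^n$. On the unit tangent bundle $SM$ we have the geodesic flow $\phi_t$, and $\gamma_\xi$ is the geodesic with initial velocity $\xi$. Let $\sigma$ be the rotation invariant probability measure on each fiber. The Liouville measure $d\mu=d\sigma\, d\vol$ is invariant under $\phi_t$.

\subsection{Distance functions from poles}\label{poles}
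A point $p$ of a complete manifold is a \emph{pole} if every geodesic starting at $p$ is minimizing for all positive times. Then $\exp_p$ is a diffeomorphism and $d_p$ is smooth away from $p$. All points are poles if and only if $M$ is simply connected and has no conjugate points.

\begin{lemma}\label{hess}
For every compact set $K\subset M$ there is a constant $C_K$ such that $|\Hess d_p|\leq C_K$ on $K$ for every pole $p$ with $d(p,K)\geq1$.
\end{lemma}

\begin{proof}
Take $s\in(0,1)$ smaller than the injectivity radius at all points of the closed $1$-neighborhood of $K$. Given $x\in K$, let $x_-$ and $x_+$ be the points of the ray from $p$ through $x$ lying at distance $s$ before and after $x$. Then
\[
d_p(x_+)-d_{x_+}\leq d_p\leq d_p(x_-)+d_{x_-},
\]
with equalities at $x$. Hence $-\Hess d_{x_+}\leq\Hess d_p\leq\Hess d_{x_-}$ at $x$, and the outer terms are bounded by compactness.
\end{proof}

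\begin{lemma}\label{borsuk}
If a continuous map $f\colon\Sph^{n-1}\to\Sph^{n-1}$ satisfies $f(y)\neq f(-y)$ for all $y$, then it has odd degree. In particular it is onto.
\end{lemma}

\begin{proof}
Normalizing $f(y)-tf(-y)$, $0\leq t\leq1$, gives a homotopy from $f$ to an odd map. Odd maps have odd degree by Borsuk's theorem.
\end{proof}

\subsection{Asymptotically normed manifolds. Some examples}\label{normedsec}

\begin{definition}\label{normed}
A complete Riemannian $n$-manifold $M$ is \emph{asymptotically normed} if there are an $n$-dimensional normed space $(E,\|\cdot\|)$ and a map $\Phi\colon M\to E$, whose image is a net, with the following property. For each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{an}
\bigl|\,\|\Phi(x)-\Phi(x')\|-d(x,x')\bigr|\leq\eps\, d(x,x')+C_\eps\qquad\text{for all }x,x'\in M.
\end{equation}
\end{definition}

Changing $\Phi$ by a bounded amount does not affect the definition. We may therefore assume that $\Phi$ is constant on the pieces of a countable Borel partition, and that $\Phi(o)=0$ for a chosen point $o$.

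\begin{example}\label{burago}
By a theorem of Burago \cite{Bu}, for each $\Z^n$-periodic metric $g_0$ on $\R^n$ there is a norm such that $d_{g_0}(x,x')-\|x-x'\|$ is bounded. So $(\R^n,g_0)$ is asymptotically normed.
\end{example}

\begin{example}
In Theorem \ref{gap} it is not enough to have \eqref{an} for a single small $\eps$. Let $f$ be smooth and convex, with $f(r)=r$ near $0$ and $f'=1+\eps$ for large $r$. The metric $dr^2+f(r)^2g_{\Sph^{n-1}}$ has bounded non-positive curvature and is $(1+\eps)$-bi-Lipschitz to $\R^n$, but it is not flat.
\end{example}

\begin{lemma}\label{folner}
Let $M$ be asymptotically normed, with Ricci curvature bounded from below, and put $B_R=B_R(o)$. There is $C_0$ such that $\vol(B_R)\leq C_0R^n$ for all $R>0$. Moreover, for every $T>0$ and every bounded measurable function $h$ on $SM$,
\begin{equation}\label{inv}
\sup_{|t|\leq T}\Bigl|\int_{SB_R}h\circ\phi_t\,d\mu-\int_{SB_R}h\,d\mu\Bigr|=o(R^n)\qquad\text{as }R\to\infty .
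\end{equation}
\end{lemma}

\begin{proof}
Tile $E$ by congruent cubes. By \eqref{an} with $\eps=1/2$, their preimages under $\Phi$ have uniformly bounded diameter. By Bishop's inequality they have uniformly bounded volume. For $R\geq1$ the set $\Phi(B_R)$ meets $O(R^n)$ cubes, and the first assertion follows.

For $\eps\in(0,1)$, the image of $B_{R+T}\setminus B_{R-T}$ lies in a shell $\bigl|\|y\|-R\bigr|\leq\eps R+C(\eps,T)$. For large $R$ this shell meets at most $C\eps R^n$ cubes, with $C$ independent of $\eps$. Hence $\vol(B_{R+T}\setminus B_{R-T})=o(R^n)$. The left side of \eqref{inv} is at most $\sup|h|$ times this volume.
\end{proof}

We shall also use two known results.

\begin{theoremA}[John \cite{John}]\label{john}
Every $n$-dimensional normed space $(E,\|\cdot\|)$ has an inner product, with norm $|\cdot|$, together with finitely many vectors $u_j$ with $|u_j|=1$ and numbers $\lambda_j>0$, such that for all $y\in E$
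\[
|\langle u_j,y\rangle|\leq\|y\|\leq|y|,\qquad \sum_j\lambda_j\langle u_j,y\rangle u_j=y,\qquad\sum_j\lambda_j=n .
\]
\end{theoremA}

\begin{theoremA}[{\cite{Co}, \cite[Theorem 5.9]{CC}}]\label{volconv}
Let $(M_i,x_i)$ be complete $n$-manifolds with $\Ric\geq-\Lambda$ and $\inf_i\vol(B_1(x_i))>0$, converging to $(Y,y)$ in the pointed Gromov--Hausdorff sense. Then $\vol(B_\ell(x_i))$ converges to the Hausdorff measure $\mathcal H^n(B_\ell(y))$ for every $\ell>0$.
\end{theoremA}

\subsection{The extrinsic distance along geodesics}\label{monosec}
The next proposition plays the role that the Bishop--G\"unther theorem has in \cite{BGP}. Integrating an inequality along geodesics against the Liouville measure is a method that goes back to Santal\'o, Berger and Croke; compare \cite{Cr2,BE}.

\begin{proposition}\label{mono}
Let $M$ be complete, simply connected and without conjugate points. Suppose that $Q(t)=\vol(B_t(o))/\omega_nt^n$ is bounded. Then
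\[
\Theta(\rho)=\frac2\pi\int_0^{\pi/2}Q\Bigl(\frac{\rho}{\sin\theta}\Bigr)\,d\theta
\]
is non-decreasing on $(0,\infty)$ and tends to $1$ as $\rho\to0$. If $\Theta$ is constant, then $M$ is isometric to $\R^n$.
\end{proposition}

\begin{proof}
The limit at $0$ follows by dominated convergence. Put $r=d_o$. For a unit vector $\xi$ at a point other than $o$, define
\[
c(\xi)=\langle\nabla r,\xi\rangle,\qquad q(\xi)=r\sqrt{1-c(\xi)^2},\qquad m(\xi)=\min_{t\in\R}r(\gamma_\xi(t)).
\]
Along a geodesic, $c=r'$ and $q=r|\nabla^\perp r|$, where $\nabla^\perp r$ is the part of $\nabla r$ normal to the geodesic.

Fix $\rho>0$, and on $\{r>\rho\}$ put $c_\rho=\sqrt{1-\rho^2/r^2}$. Define two functions on $SM$ by
\[
L_\rho=\begin{cases}-1,& r<\rho,\\ 0,& r=\rho,\\ (|c|/c_\rho-1)_+,& r>\rho,\end{cases}
\qquad
D_\rho=\begin{cases}0,& r\leq\rho,\\ (1-|c|/c_\rho)_+,& m<\rho<r,\\ (|c|/c_\rho-1)_+,& m\geq\rho,\ r>\rho.\end{cases}
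\]
On $\{r>\rho\}$, the number $q-\rho$ has the sign of $c_\rho-|c|$. Also $q\le r$ and $m\le r$. It follows that
\begin{equation}\label{between}
D_\rho(\xi)>0\quad\text{whenever $\rho$ lies strictly between $m(\xi)$ and $q(\xi)$.}
\end{equation}

We first express the variation of $\Theta$ in terms of $L_\rho$. Let
\[
H(s)=\int_0^{\arcsin(\min\{s,1\})}\sin^n\theta\,d\theta,\qquad k(s)=sH'(s)-nH(s)\quad(s\neq1).
\]
For $s=\sin\beta<1$, the reduction formula for $\int\sin^n\theta\,d\theta$ gives
\[
k(s)=\frac{\sin^{n+1}\beta}{\cos\beta}-nH(s)=(n-1)\int_0^\beta\Bigl(\frac{\cos\theta}{\cos\beta}-1\Bigr)\sin^{n-2}\theta\,d\theta .
\]
It also gives $nH(1)=(n-1)\int_0^{\pi/2}\sin^{n-2}\theta\,d\theta$, and for $s>1$ we have $k(s)=-nH(1)$. Writing $|c|=\cos\theta$ on the fiber, we obtain
\begin{equation}\label{fiber}
\int_{S_xM}L_\rho\,d\sigma=\frac{k(\rho/r(x))}{nH(1)}\qquad\text{if } r(x)\neq0,\rho .
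\end{equation}
On the other hand, by Fubini's theorem,
\[
\Theta(\rho)=\frac{2}{\pi\omega_n}\int_M\rho^{-n}H(\rho/r)\,d\vol .
\]
The integrand is locally absolutely continuous in $\rho$, with derivative $\rho^{-n-1}k(\rho/r)$. The function $k$ is locally integrable, is constant on $(1,\infty)$, and is $O(s^{n+1})$ at $0$. Thus, for $0<a<b$, we have $\int_a^b|k(\rho/r)|\,d\rho\leq C(1+r)^{-n-1}$. The right side is integrable over $M$ because $Q$ is bounded. Since $L_\rho$ does not change sign on any fiber, it is integrable for almost every $\rho$, and
\begin{equation}\label{variation}
\Theta(b)-\Theta(a)=\frac{2nH(1)}{\pi\omega_n}\int_a^b\rho^{-n-1}\int_{SM}L_\rho\,d\mu\,d\rho .
\end{equation}

Next we claim that, for every geodesic $\gamma$ along which $L_\rho$ is integrable,
\begin{equation}\label{line}
\int_\R L_\rho(\gamma'(t))\,dt\geq\int_\R D_\rho(\gamma'(t))\,dt .
\end{equation}
If $m\geq\rho$ on $\gamma$, the two integrands coincide. If $m<\rho$, then along $\gamma$
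\[
L_\rho\geq \mathbf 1_{\{r>\rho\}}\frac{|r'|}{c_\rho}-1+D_\rho .
\]
Take $t_0$ with $r(\gamma(t_0))<\rho$. As $\gamma$ is minimizing, $r\to\infty$ at both of its ends. So for $R>\rho$ there are $t_-<t_0<t_+$ with $r(\gamma(t_\pm))=R$, and
\[
t_+-t_-=d(\gamma(t_-),\gamma(t_+))\leq2R .
\]
On $\{r>\rho\}$, the function $r'/c_\rho$ is the derivative of $\sqrt{r^2-\rho^2}$. Therefore the integral of $\mathbf 1_{\{r>\rho\}}|r'|/c_\rho$ over each of $[t_-,t_0]$ and $[t_0,t_+]$ is at least $\sqrt{R^2-\rho^2}$. Hence
\[
\int_{t_-}^{t_+}L_\rho\,dt\geq2\sqrt{R^2-\rho^2}-2R+\int_{t_-}^{t_+}D_\rho\,dt ,
\]
and \eqref{line} follows by letting $R\to\infty$.

Because all geodesics minimize, the geodesic flow is a free and proper action of $\R$. So $SM$ is the product of the space of oriented geodesics with $\R$, and the invariant measure $\mu$ is the product of a measure on that space with $dt$. Integrating \eqref{line} gives
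\[
\int_{SM}L_\rho\,d\mu\geq\int_{SM}D_\rho\,d\mu\geq0
\]
for almost every $\rho$. By \eqref{variation}, $\Theta$ is non-decreasing.

Suppose finally that $\Theta$ is constant. Then $D_\rho(\xi)=0$ for almost every pair $(\rho,\xi)$, and \eqref{between} gives $q=m$ almost everywhere. Put $u=r^2/2$. The function $q^2=2u-du(\xi)^2$ is smooth on $SM$, and $m$ is invariant under the flow, so $q^2$ is invariant too. Differentiating along the flow,
\[
du(\xi)\bigl(1-\Hess u(\xi,\xi)\bigr)=0 .
\]
The set where $du(\xi)\neq0$ is dense, so $\Hess u=g$. In normal coordinates at $o$, $\nabla u$ is the position vector field, and the equation says that the coefficients of $g$ are constant along rays. Thus $\exp_o$ is an isometry.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{sec3}

We identify $X$ with $\varphi(X)$. After a translation we may assume that $0\in X$, and we write $o$ for this point of $M$. For $v\in\Sph^{n-1}$, let $\mathcal B_v$ be the set of $1$-Lipschitz functions $b\colon M\to\R$ with $b(p)=\langle p,v\rangle$ for all $p\in X$. It is not empty, since it contains $\sup_{p\in X}(\langle p,v\rangle-d_p)$, and $\mathcal B_{-v}=-\mathcal B_v$.

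The first step, that the points of the net are poles, is due to Eilat and Klartag \cite{EK}. We prove it in the form that we need.

\begin{lemma}\label{lines}
Let $p\in X$.
\begin{enumerate}
\item For each $v\in\Sph^{n-1}$ there is a minimizing geodesic $\gamma_{p,v}\colon\R\to M$ such that $\gamma_{p,v}(0)=p$ and $b(\gamma_{p,v}(t))=b(p)+t$ for all $t\in\R$ and $b\in\mathcal B_v$.
\item If a geodesic $\gamma$ with $\gamma(0)=p$ satisfies $b(\gamma(t))=b(p)+t$ for some $t>0$ and some $b\in\mathcal B_v$, then $\gamma=\gamma_{p,v}$.
\item The map $\xi_p\colon\Sph^{n-1}\to S_pM$, $\xi_p(v)=\gamma_{p,v}'(0)$, is continuous and odd. Hence it is onto, and $p$ is a pole.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $p_k\in X$ within $\delta$ of $p+kv$. For $b\in\mathcal B_v$,
\[
d(p,p_k)-\bigl(b(p_k)-b(p)\bigr)=|p_k-p|-\langle p_k-p,v\rangle\longrightarrow0 .
\]
A subsequence of minimizing segments from $p$ to $p_k$ converges to a ray. Since $b$ is $1$-Lipschitz, it increases at unit rate along this ray. Using $-v$ we find a ray along which every $b\in\mathcal B_v$ decreases at unit rate. The union of the two rays is a unit speed curve along which a $1$-Lipschitz function increases at unit rate. It is therefore a minimizing geodesic, which proves (1).

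In (2), the path formed by $\gamma_{p,v}|_{[-1,0]}$ and $\gamma|_{[0,t]}$ is minimizing for the same reason, so it has no corner.

Applying (2) to $t\mapsto\gamma_{p,v}(-t)$ shows that $\xi_p$ is odd. Let $v_k\to v$ and $b_k\in\mathcal B_{v_k}$. Along a subsequence, $b_k$ converges locally uniformly to some $b\in\mathcal B_v$, and $\xi_p(v_k)$ converges to some $\xi$. Then $b(\gamma_\xi(1))=b(p)+1$, so $\xi=\xi_p(v)$ by (2). Thus $\xi_p$ is continuous, and it is onto by Lemma \ref{borsuk}.
\end{proof}

To prove assertion (1) of the theorem, take a locally finite triangulation of $\R^n$ by simplices of diameter at most $\delta$. Send each vertex to a point of $X$ within distance $\delta$ of it. The images of two vertices of one simplex are then at distance at most $3\delta$.

We extend this to a continuous map $\iota\colon\R^n\to M$, by induction on the skeleta, so that each $k$-simplex is mapped into the closed ball of radius $3k\delta$ about the image of one of its vertices. The inductive hypothesis puts the boundary of the simplex in such a ball. That ball is centered at a pole, so it is contractible and the extension exists. Thus, for each $y\in\R^n$ there is $p\in X$ with
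\begin{equation}\label{near}
|y-p|\leq2\delta,\qquad d(\iota(y),p)\leq3n\delta .
\end{equation}
With $D=(3n+2)\delta$, it follows that
\[
\bigl|d_o(\iota(y))-|y|\bigr|\leq D,\qquad d(\iota(y),\iota(-y))\geq2|y|-2D .
\]

Let $|y|=R>2D$. The points $\iota(y)$ and $\iota(-y)$ do not lie on one ray from $o$, for in that case their distance would be at most $2D$. By Lemma \ref{borsuk}, the restriction of $\exp_o^{-1}\circ\,\iota$ to the sphere $\{|y|=R\}$ has odd degree about the origin. Its values have length at least $R-D$. Hence the image under $\iota$ of the ball $\{|y|\leq R\}$ contains $B_{R-D}(o)$. So $\iota$ is onto, and (1) follows from \eqref{near}.

For assertion (2) we show that two neighboring points of the net, when far away, are seen from a given point in almost the same direction.

\begin{lemma}\label{angle}
Fix $\rho>1$. Then $|\nabla d_p-\nabla d_q|\to0$ uniformly on $B_{\rho-1}(o)$ as $|p|\to\infty$, uniformly over the pairs $p,q\in X$ with $|p-q|\leq4\delta$.
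\end{lemma}

\begin{proof}
Write $\hat p=p/|p|$, and let $x\in B_\rho(o)$. By Lemma \ref{lines} there is $v$ with $x=\gamma_{p,v}(d_p(x))$. Take $b\in\mathcal B_v$, so that
\[
b(x)=\langle p,v\rangle+d_p(x).
\]
Since $b(o)=0$, we have $b(x)\leq\rho$. Also $d_p(x)\geq|p|-\rho$. Therefore $\langle\hat p,v\rangle\leq-1+2\rho/|p|$, that is, $|v+\hat p|^2\leq4\rho/|p|$. Consequently
\begin{align*}
d_q(x)\geq b(x)-b(q)&=d_p(x)-\langle q-p,v\rangle\\
&\geq d_p(x)+\langle q-p,\hat p\rangle-8\delta\sqrt{\rho/|p|}.
\end{align*}
Exchanging $p$ and $q$, we get on all of $B_\rho(o)$
\[
\langle q-p,\hat p\rangle-8\delta\sqrt{\rho/|p|}\;\leq\; d_q-d_p\;\leq\;\langle q-p,\hat q\rangle+8\delta\sqrt{\rho/|q|}.
\]
As $|\hat p-\hat q|\leq8\delta/|p|$, the oscillation $\eta$ of $d_q-d_p$ on $B_\rho(o)$ tends to $0$.

By Lemma \ref{hess}, for large $|p|$ the Hessian of $d_q-d_p$ is bounded on $B_\rho(o)$ by a constant $C$ independent of $p$ and $q$. Taylor's formula along geodesics gives $|\nabla d_q-\nabla d_p|\leq\eta/s+Cs$ on $B_{\rho-1}(o)$ for every $s\in(0,1]$. The lemma follows.
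\end{proof}

Fix $\rho>1$ and let $R$ be large. Cover the sphere $\Sigma_R=\{|y|=R\}\subset\R^n$ by finitely many open balls of radius $2\delta$ with centers $p_j\in X$, each of which meets $\Sigma_R$. Let $\{\chi_j\}$ be a partition of unity on $\Sigma_R$ subordinate to this cover. For $x\in B_{\rho-1}(o)$ define
\[
Z_x\colon\Sigma_R\to T_xM,\qquad Z_x(y)=\sum_j\chi_j(y)\,\nabla d_{p_j}(x).
\]
This is continuous in $(x,y)$. By Lemma \ref{angle} there are numbers $\eps_R\to0$, independent of $x$ and $y$, such that
\begin{equation}\label{close}
|Z_x(y)-\nabla d_{p_j}(x)|\leq\eps_R\qquad\text{whenever }\chi_j(y)\neq0 .
\end{equation}
So for large $R$ the maps $Z_x/|Z_x|\colon\Sigma_R\to S_xM$ are defined. The parity of their degree does not depend on $x$, because $B_{\rho-1}(o)$ is connected.

We compute it at $x=o$. If $p\in X\setminus\{o\}$ and $b\in\mathcal B_{\hat p}$, then $b(p)-b(o)=|p|=d(o,p)$. By Lemma \ref{lines}(2), the segment from $o$ to $p$ is part of $\gamma_{o,\hat p}$. Hence $\nabla d_p(o)=-\xi_o(\hat p)$. As $\xi_o$ is uniformly continuous, $Z_o(y)$ is uniformly close to $-\xi_o(y/R)$ for large $R$. The latter map is odd, so the degree is odd.

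It follows that $Z_x/|Z_x|$ is onto for every $x\in B_{\rho-1}(o)$. By \eqref{close}, every $\xi\in S_xM$ is within $2\eps_R$ of one of the vectors $\nabla d_{p_j}(x)$. The geodesic with initial velocity $\nabla d_{p_j}(x)$ is a ray, being part of a ray from the pole $p_j$. A limit of rays is a ray, so letting $R\to\infty$ we see that $\gamma_\xi$ is a ray. Thus $x$ is a pole. Since $\rho$ is arbitrary, all points of $M$ are poles, and assertion (2) is proved. \qed

\section{Proof of Theorem \ref{gap}}\label{sec4}

Let $\Ric\geq-\Lambda$, let $\Phi\colon M\to E$ be as in Definition \ref{normed}, and give $E$ the inner product of Theorem \ref{john}. We write $B_R=B_R(o)$ and take $C_0$ from Lemma \ref{folner}. Our aim is the inequality
\begin{equation}\label{upper}
\limsup_{R\to\infty}\frac{\vol(B_R)}{\omega_nR^n}\leq1 .
\end{equation}

We begin with a map that almost preserves the distance between the endpoints of most geodesic segments. The construction adapts the argument of \cite{BI}, with averages over large balls in place of the ergodic theorem.

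\begin{lemma}\label{mapF}
For every $\eps\in(0,1/3)$ there is a $\sqrt n$-Lipschitz map $F\colon M\to(E,|\cdot|)$ such that the functions
\[
a_t(\xi)=\frac{F(\gamma_\xi(t))-F(\gamma_\xi(0))}{t}
\]
satisfy, for every $t>0$,
\begin{equation}\label{defect}
\limsup_{R\to\infty}R^{-n}\int_{SB_R}\bigl(|a_t|-1\bigr)^2\,d\mu\leq6C_0\eps .
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
f_j(x)=\inf_{x'\in M}\bigl(\langle u_j,\Phi(x')\rangle+(1+\eps)\,d(x,x')\bigr),\qquad F=\frac1{1+\eps}\sum_j\lambda_jf_ju_j .
\]
By \eqref{an} and the inequality $|\langle u_j,y\rangle|\leq\|y\|$, we have
\[
\langle u_j,\Phi\rangle-C_\eps\leq f_j\leq\langle u_j,\Phi\rangle .
\]
Hence $|(1+\eps)F-\Phi|\leq nC_\eps$. Since $\|\cdot\|\leq|\cdot|$, it follows that
\begin{equation}\label{lowerF}
|F(x)-F(x')|\geq(1-2\eps)\,d(x,x')-(2n+1)C_\eps .
\end{equation}

For real numbers $s_j$ we have $|\sum\lambda_js_ju_j|^2\leq\sum\lambda_js_j^2$. Indeed, if $w=\sum\lambda_js_ju_j$, then
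\[
|w|^2=\sum\lambda_js_j\langle u_j,w\rangle\leq\Bigl(\sum\lambda_js_j^2\Bigr)^{1/2}|w|.
\]
Each $f_j$ is $(1+\eps)$-Lipschitz, so $F$ is $\sqrt n$-Lipschitz. Moreover, at almost every $x$,
\begin{equation}\label{energy}
\int_{S_xM}|dF(\xi)|^2\,d\sigma\leq\frac1{(1+\eps)^2}\sum_j\lambda_j\frac{|\nabla f_j|^2}{n}\leq1 .
\end{equation}

Fix $t>0$. By the theorems of Rademacher and Fubini, $a_t(\xi)=\frac1t\int_0^tdF(\phi_s\xi)\,ds$ for almost every $\xi$. Jensen's inequality, \eqref{inv} and \eqref{energy} give
\[
\int_{SB_R}|a_t|^2\,d\mu\leq\vol(B_R)+o(R^n).
\]
All geodesics minimize, so by \eqref{lowerF} there is an integer $N$ with $|a_{Nt}|\geq1-3\eps$ on all of $SM$. Now $a_{Nt}=\frac1N\sum_{i=0}^{N-1}a_t\circ\phi_{it}$. Using \eqref{inv} again,
\[
\int_{SB_R}|a_t|\,d\mu\geq(1-3\eps)\vol(B_R)-o(R^n).
\]
Expanding the square in \eqref{defect}, we find that the integral is at most $6\eps\vol(B_R)+o(R^n)$.
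\end{proof}

\begin{lemma}\label{local}
Given $\ell\geq1$ and $\eta>0$, there is $\tau=\tau(n,\Lambda,\ell,\eta)>0$ with the following property. Let $x$ be a point of a complete $n$-manifold with $\Ric\geq-\Lambda$, and let $F$ be a $\sqrt n$-Lipschitz map from the manifold to $\R^n$ such that
\[
\int_{B_{3\ell}(x)}\int_{B_{3\ell}(x)}\bigl(|F(y)-F(z)|-d(y,z)\bigr)^2\,dz\,dy\leq\tau .
\]
Then $\vol(B_\ell(x'))\leq(1+\eta)\,\omega_n\ell^n$ for every $x'\in B_\ell(x)$.
\end{lemma}

\begin{proof}
Otherwise there are $M_i$, $x_i$, $x_i'$ and $F_i$ for which the integrals tend to $0$ and $\vol(B_\ell(x_i'))>(1+\eta)\omega_n\ell^n$. Let $0<s\le\ell$. The balls of radius $s$ centered in $B_\ell(x_i')$ are contained in $B_{3\ell}(x_i)$. By the Bishop--Gromov inequality, their volumes are bounded below by a positive constant independent of $i$. The functions $|F_i(y)-F_i(z)|-d(y,z)$ are uniformly Lipschitz, so they tend to $0$ uniformly on $B_\ell(x_i')\times B_\ell(x_i')$.

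Pass to a subsequence such that $(M_i,x_i')$ converges to a space $(Y,y)$. The maps $F_i-F_i(x_i')$ subconverge to an isometric embedding of $B_\ell(y)$ into a Euclidean ball of radius $\ell$. Hence $\mathcal H^n(B_\ell(y))\leq\omega_n\ell^n$, which contradicts Theorem \ref{volconv}.
\end{proof}

Fix $\eta\in(0,1)$. For $y\in E$ and $\ell\geq1$, put
\[
W_y=\{x\in M:\|\Phi(x)-y\|<(1-\eta)\ell\}.
\]
The image of $\Phi$ is a net. So, by \eqref{an} with $\eps=\eta/2$, we can fix $\ell$ so large that each $W_y$ is contained in some ball $B_\ell(x_y)$. Let $U$ be the open set of those $x\in M$ for which
\[
\vol(B_\ell(x'))>(1+\eta)\,\omega_n\ell^n\qquad\text{for some }x'\in B_\ell(x).
\]
We claim that
\begin{equation}\label{null}
\vol(U\cap B_R)=o(R^n).
\end{equation}

Take $\eps\in(0,1/3)$ and the corresponding map $F$ of Lemma \ref{mapF}. Below, $C$ denotes constants that depend only on $n$, $\Lambda$ and $\ell$. Bishop's bound for the volume element in polar coordinates gives
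\[
\psi(y):=\int_{B_{6\ell}(y)}\bigl(|F(y)-F(z)|-d(y,z)\bigr)^2dz\leq C\int_0^{6\ell}\int_{S_yM}\bigl(|a_t|-1\bigr)^2\,d\sigma\,dt .
\]
By Lemma \ref{local}, $\int_{B_{3\ell}(x)}\psi>\tau$ for every $x\in U$. We integrate this over $U\cap B_R$. Since balls of radius $3\ell$ have volume at most $C$, we get
\[
\tau\vol(U\cap B_R)\leq C\int_{B_{R+3\ell}}\psi\leq C\int_0^{6\ell}\int_{SB_{R+3\ell}}\bigl(|a_t|-1\bigr)^2\,d\mu\,dt .
\]
After division by $R^n$, the inner integral on the right is bounded uniformly in $t$ and $R\ge1$. So Fatou's lemma and \eqref{defect} yield
\[
\limsup_{R\to\infty}R^{-n}\vol(U\cap B_R)\leq CC_0\,\eps/\tau .
\]
Neither $U$ nor $\tau$ depends on $\eps$, and \eqref{null} follows.

If $W_y$ contains a point $x\notin U$, then $x_y\in B_\ell(x)$, and so $\vol(B_\ell(x_y))\leq(1+\eta)\omega_n\ell^n$. Therefore, for every $y\in E$,
\[
\vol(W_y\setminus U)\leq(1+\eta)\,\omega_n\ell^n .
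\]
Normalize the Lebesgue measure of $E$ so that the unit ball of $\|\cdot\|$ has measure $1$. Each $x\in M$ belongs to $W_y$ for a set of $y$ of measure $(1-\eta)^n\ell^n$. If $W_y$ meets $B_R$, then $\|y\|\leq(1+\eta)R+C_\eta+\ell$ by \eqref{an}. By Fubini's theorem,
\begin{align*}
(1-\eta)^n\ell^n\vol(B_R\setminus U)&=\int_E\vol\bigl((W_y\cap B_R)\setminus U\bigr)\,dy\\
&\leq\bigl((1+\eta)R+C_\eta+\ell\bigr)^n(1+\eta)\,\omega_n\ell^n .
\end{align*}
Together with \eqref{null}, this gives
\[
\limsup_{R\to\infty}\frac{\vol(B_R)}{\omega_nR^n}\leq\frac{(1+\eta)^{n+1}}{(1-\eta)^n},
\]
and \eqref{upper} follows by letting $\eta\to0$.

We can now trap the volume quotient. The function $Q$ of Proposition \ref{mono} is bounded, by Lemma \ref{folner}. That proposition and \eqref{upper} give, for every $\rho>0$,
\[
1\leq\Theta(\rho)\leq\lim_{s\to\infty}\Theta(s)\leq\limsup_{R\to\infty}Q(R)\leq1 .
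\]
So $\Theta$ is constant, and $M$ is isometric to $\R^n$. \qed

\section{Proof of Theorem \ref{main} and Corollary \ref{periodic}}\label{sec5}

Let $X$ be a $\delta$-net and $\varphi\colon X\to M$ as in Theorem \ref{main}. By Theorem \ref{structure}(1), for each $x\in M$ we can choose $\Phi(x)\in X$ with $d(x,\varphi(\Phi(x)))\leq3n\delta$, in such a way that $\Phi\circ\varphi$ is the identity. The image of $\Phi$ is $X$, and
\[
\bigl|\,|\Phi(x)-\Phi(x')|-d(x,x')\bigr|\leq6n\delta .
\]
Thus $M$ is asymptotically normed. It is simply connected and has no conjugate points, by Theorem \ref{structure}(2). Theorem \ref{gap} shows that $M$ is isometric to $\R^n$. A distance preserving map from a subset of $\R^n$ into $\R^n$ extends to an isometry, and this proves Theorem \ref{main}.

In Corollary \ref{periodic}, the metric $g$ is bi-Lipschitz to $g_0$, hence complete. Given $\eps>0$, choose a closed ball $K\subset\R^n$ outside which the lengths of curves in the two metrics differ by a factor at most $1+\eps$. If a minimizing geodesic of either metric meets $K$, replace its part between the first and the last point in $K$ by a straight segment. The segment has bounded length in both metrics. This gives
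\[
d_g\leq(1+\eps)\,d_{g_0}+C_\eps,\qquad d_{g_0}\leq(1+\eps)\,d_g+C_\eps .
\]
By Example \ref{burago}, $(\R^n,g)$ is asymptotically normed, and Theorem \ref{gap} applies. \qed

\end{document}
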